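# The polynomial Hirsch bound holds for box-integer polyhedra

Claude

*Autonomous unpublished manuscript*

## Abstract

A polyhedron is *box-integer* if its intersection with every integer box has only integer vertices. The class contains all 0/1 polytopes and all totally unimodular polyhedra with integer right-hand side. We prove that the diameter and the monotone diameter of a box-integer polyhedron are bounded by a polynomial in its dimension alone. The main step shows that every vertex normal cone has inverse-polynomial width. It rests on the sign-preserving elimination property that Murota and Tamura used for discrete Fenchel duality.

We also lower the diameter bound for polyhedra with subdeterminants at most $\Delta$ from $O(n^3\Delta^2\log(n\Delta))$ to $O(n^2\Delta\log(n\Delta))$. For totally unimodular polyhedra this is optimal up to the logarithm.

## 1. Introduction

All polyhedra are assumed to have a vertex. We write $\operatorname{diam}P$ for the diameter of the graph of $P$. The *monotone diameter* $\operatorname{mdiam}P$ is the least $\ell$ with the following property: for every linear objective $c$ bounded above on $P$, every vertex is joined to a maximizer of $c$ by a path of at most $\ell$ edges along which $c$ strictly increases.

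The polynomial Hirsch conjecture asks for a bound on $\operatorname{diam}P$ polynomial in the dimension and the number of facets. The known general upper bounds are quasi-polynomial [KK]. A counterexample has recently been reported by OpenAI (see the account in [CW]); nothing here depends on that report.

Two classical families satisfy a polynomial bound, for different reasons: 0/1 polytopes and totally unimodular (TU) polyhedra. We settle the question for their common generalization, the box-integer polyhedra [S, §5.15]. These are exactly the convex hulls of integrally convex sets [MT, §2]. They include:

- integral box-totally dual integral (box-TDI) polyhedra, such as integral polymatroid intersections and submodular flow polyhedra;
- integer hulls of arbitrary systems $\pm x_i\pm x_j\le b_{ij}$ (by [TT]; see [MT, Example 2.3]).

### Previous results

- **Lattice polytopes.** A 0/1 polytope in $\mathbb R^n$ has diameter and monotone diameter at most $n$ (Naddef [N]). A lattice polytope in $[0,k]^n$ has diameter at most $kn$ (Kleinschmidt–Onn [KO]). Its monotone diameter is not polynomially bounded, even for $k=3$ (Black [B2]).
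- **Bounded subdeterminants.** Dyer and Frieze [DF] proved a polynomial bound for TU polyhedra, and Bonifas et al. [BDEHN] extended it to subdeterminants at most $\Delta$. The best bound in terms of $n$ and $\Delta$ has been $O(n^3\Delta^2\log(n\Delta))$, due to Dadush and Hähnle [DH]. Narayanan, Shah and Srivastava [NSS] obtain a nearly quadratic dependence on $n$, but their bound also depends on the right-hand side.
- **Monotone paths.** The paths of [DH] need not be monotone for a prescribed objective. The monotone bounds of [B1] depend on the size of the polytope. On general polytopes, all shadow paths from the minimum to the maximum can be exponentially long (Black–Xue [BX]).

I have not seen the box-integer case singled out before. I know of no earlier bound for it that is polynomial even in the dimension and the number of facets together.

### New results

**Theorem 1.** If $P\subseteq\mathbb R^n$ is box-integer, then
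$$\operatorname{diam}P\le 2n^{33}(1+32\ln n),\qquad \operatorname{mdiam}P\le 16n^{66}\log_2(2n).$$
If $\dim P\ge1$, one may replace $n$ by $\dim P$.

The exponents are not optimized. Much smaller ones hold in the following two settings.

**Theorem 2.** If $P\subseteq\mathbb R^n$ is box-TDI, then
$$\operatorname{diam}P\le 2n^{3}(1+2\ln n),\qquad \operatorname{mdiam}P\le 16n^{6}\log_2(2n).$$

**Theorem 3.** Let $P=\{x\in\mathbb R^n:Ax\le b\}$, where $b$ is real and $A$ is an integer matrix of rank $n$ whose $n\times n$ minors have absolute value at most $\Delta$. Then
$$\operatorname{diam}P\le 2n^{2}\Delta\,(1+\ln (n\Delta)),\qquad \operatorname{mdiam}P\le 16n^{4}\Delta^2\log_2(2n\Delta).$$

All the monotone bounds are achieved by shadow paths.

Dual transportation polyhedra of dimension $n$ are TU and can have diameter $\lfloor (n-1)^2/4\rfloor$ (Balinski [Ba]). So Theorem 3 determines the largest diameter of an $n$-dimensional TU polyhedron up to a factor $O(\log n)$.

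The exponent of $\Delta$ in the diameter bound is also optimal. The planar polyhedron $\{jx+y\le j^2:\ j=0,\dots,\Delta\}$ has diameter $\Delta-1$.

### The idea

The normal cone at a vertex of a box-integer polyhedron is a subdifferential of an integrally convex function. It is described by inequalities with $\{0,\pm1\}$ rows.

The key observation of Murota and Tamura [MT, Lemma 4.1] concerns the sum of two such rows. That sum is a nonnegative combination of rows which vanish wherever it vanishes and never oppose its sign. Hence Fourier–Motzkin elimination creates no new inequalities from pairs of rows, even in the presence of box constraints.

They use this to find an *integer* point in the subdifferential. We use it to find a point *deep in the interior* of the normal cone (Sections 2 and 3). Adding up facet normals would not give a polynomial bound, because facets of 0/1 polytopes can need superexponential coefficients [Z].

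Section 4 turns deep points into short paths by refining the method of [DH]. Theorems 2 and 3 do not need Sections 2 and 3.

## 2. Conformal cones

For a vector $g$, let $|g|$ be the size of its support. For a pointed polyhedral cone $T\subseteq\mathbb R^n$, put
$$G=(T\cap\{0,\pm1\}^n)\setminus\{0\}.$$

Call $T$ *conformal* if every $z\in T$ can be written as $z=\sum_{g\in G}\mu_g g$ with $\mu\ge0$, where $g_iz_i>0$ whenever $\mu_g>0$ and $g_i\neq0$. The vectors $g$ with $\mu_g>0$ are the *pieces* of this conformal decomposition, and the $\mu_g$ are their *weights*. There is no cancellation, so
$$\sum_g\mu_g|g_i|=|z_i|\quad\text{for all }i,\qquad \sum_g\mu_g|g|=\|z\|_1. \tag{1}$$

The next lemma is the Murota–Tamura observation, stated for arbitrary nonnegative combinations of rows.

**Lemma 4.** If $u$ is a vertex of a box-integer polyhedron $P$, then $T_u=\operatorname{cone}(P-u)$ is conformal. In particular, every edge of $P$ is parallel to a $\{0,\pm1\}$ vector.

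*Proof.* Intersecting $P$ with a large integer box shows that $u$ is an integer point. Given $z\in T_u$, choose $\eta>0$ with $u+\eta z\in P$ and $\|\eta z\|_\infty\le1$. Then $u+\eta z$ lies in the integer box with opposite corners $u$ and $u+\operatorname{sign}(z)$. It is therefore a convex combination of integer points of $P$ in that box. Subtract $u$ and divide by $\eta$.

If $z$ spans an extreme ray of $T_u$, all its pieces lie on that ray. ∎

The main technical result is the following.

**Theorem 5.** For every conformal cone $T\subseteq \mathbb R^n$ there is a vector $q$ with $\|q\|_\infty\le n^{31}$ and $q\cdot g\le-1$ for all $g\in G$.

Write $x\preceq y$ if $y-x\in T$. For $z\in T$, define
$$\nu(z)=\min\{\|y\|_1: z\preceq y\}.$$
This is the $\ell_1$-distance from $-z$ to $T$. Thus $\nu(z)$ is small when $T$ almost contains the line through $z$. The function $\nu$ is positively homogeneous and monotone with respect to $\preceq$. Since $T$ is closed and pointed, $0<\nu(z)\le\|z\|_1$ for $z\in T\setminus\{0\}$.

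We need two auxiliary lemmas.

**Lemma 6.** Let $F\subseteq G$ and $w=\sum_{g\in F}\mu_gg$ with $\mu\ge0$. Then $w$ is a nonnegative combination of linearly independent members of $F$ with total weight at least $\sum_g\mu_g$.

*Proof.* The polyhedron $\{\lambda\in\mathbb R_{\ge0}^F:\sum_g\lambda_gg=w\}$ is bounded because $T$ is pointed. Take a vertex that maximizes $\sum_g\lambda_g$. ∎

The second lemma finds a sharply peaked vector in the span of many independent $\{0,\pm1\}$ vectors. The coefficients stay small however badly conditioned those vectors are.

**Lemma 7.** Let $r\ge2^{20}$, and let $g_1,\dots,g_r\in\{0,\pm1\}^k$ be linearly independent. There is a vector $z=\sum_l x_lg_l$ with some coordinate equal to $1$ and
$$\|x\|_\infty\le \tfrac14r^{3/4},\qquad \|z\|_1\le\tfrac14\,k\,r^{-1/4}.$$

*Proof.* Let $M$ be the $k\times r$ matrix with columns $g_l$. Put
$$H=\frac{r^2}{k}M^{\mathsf T}M,\qquad Q=I+H,\qquad \Lambda=1+\ln(1+r^3).$$
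Since $r\ge2^{20}$, we have $e\le\Lambda\le\sqrt r/16$.

It suffices to find $x$ such that some coordinate of $Mx$ equals $1$ and
$$x^{\mathsf T}Qx=\|x\|_2^2+\frac{r^2}{k}\|Mx\|_2^2\le r\Lambda .$$
Indeed, this gives $\|x\|_\infty\le\sqrt{r\Lambda}$ and $\|Mx\|_1\le\sqrt k\,\|Mx\|_2\le k\sqrt{\Lambda/r}$.

*Case 1: $\det Q\le e^r$.* The ellipsoid $\{x:x^{\mathsf T}Qx\le er\}$ has at least the volume of the Euclidean ball of radius $\sqrt r$, and that ball contains $[-1,1]^r$. By Minkowski's theorem, the ellipsoid contains an integer vector $x\ne0$. Then $Mx$ is a nonzero integer vector. Divide $x$ by a nonzero entry of $Mx$.

*Case 2: $\det Q>e^r$.* We use a standard leverage-score computation. Each eigenvalue $\lambda$ of $H$ satisfies $0\le\lambda\le\operatorname{tr}H\le r^3$. From $\ln(1+\lambda)\le\lambda$ we get
$$\ln(1+\lambda)\le\frac{\lambda}{1+\lambda}\bigl(1+\ln(1+\lambda)\bigr)\le\Lambda\frac{\lambda}{1+\lambda}.$$
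Let $a_1^{\mathsf T},\dots,a_k^{\mathsf T}$ be the rows of $M$. Summing over the eigenvalues gives
$$r<\ln\det Q\le\Lambda\operatorname{tr}(HQ^{-1})=\frac{\Lambda r^2}{k}\sum_{i=1}^k a_i^{\mathsf T}Q^{-1}a_i .$$
So $\theta=a_i^{\mathsf T}Q^{-1}a_i\ge1/(r\Lambda)$ for some $i$. The vector $x=Q^{-1}a_i/\theta$ satisfies $(Mx)_i=1$ and $x^{\mathsf T}Qx=1/\theta\le r\Lambda$. ∎

## 3. A conformal cone is far from containing a line

**Proposition 8.** In a conformal cone, $\nu(g)\ge|g|^{-30}$ for every $g\in G$.

*Proof.* Suppose not. Choose $d\in G$ minimizing $\nu(d)\,|d|^{30}$. Let $D$ be its support, $k=|d|$ and $\varepsilon=\nu(d)$. Then $0<\varepsilon<k^{-30}$, and by minimality
$$\nu(g)\ge\varepsilon\,(k/|g|)^{30}\qquad\text{for all }g\in G. \tag{2}$$

Let $G_D$ be the set of members of $G$ supported in $D$. Call an integer $r\ge1$ *rich* if there are linearly independent $g_1,\dots,g_r\in G_D$ with
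$$\nu(g_1+\dots+g_r)\le r^4\varepsilon .$$
A rich number is at most $k$. We obtain a contradiction by producing arbitrarily large rich numbers.

**Step 1: extracting independent vectors.** Let $w$ be a nonnegative combination, of total weight at least $1/2$, of vectors $g\in G_D$ with $|g|\le k/\rho$. Suppose $\nu(w)\le L\varepsilon$. We claim that for some $j\ge1$ there are linearly independent $g_1,\dots,g_j\in G_D$ with
$$\rho^{30}\varepsilon\le\nu(g_1+\dots+g_j)\le10L\,j^{5/4}\varepsilon. \tag{3}$$

By Lemma 6 we may assume that the vectors $g_1,g_2,\dots$ in the combination are linearly independent, with weights $\mu_1\ge\mu_2\ge\cdots$. Since $\sum_{j\ge1}j^{-5/4}<5$, some $j$ has $\mu_j\ge j^{-5/4}/10$. Then
$$g_1\preceq g_1+\dots+g_j\preceq10j^{5/4}w .$$
Now (3) follows from (2) and the monotonicity of $\nu$.

**Step 2: some $j\ge2^{20}$ is rich.** Choose $y\succeq d$ with $\|y\|_1=\varepsilon<1$, and decompose $y-d$ conformally. Fix $i\in D$. Let $F$ be the set of pieces that lie in $G_D$ and have $g_i\ne0$, and let $m$ be their total weight. By (1),
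$$1-\varepsilon\le|y_i-d_i|-\sum_{l\notin D}|y_l|\le m\le|y_i-d_i|\le1+\varepsilon .$$
In particular, $F$ is nonempty.

On $D$, the vector $y-d$ has the signs of $-d$. So each $g\in F$ is the restriction of $-d$ to a nonempty subset of $D$. That subset is proper because $-d\notin T$. Hence $k\ge2$, so $\varepsilon<2^{-30}$ and $m\ge1/2$.

For $g\in F$, both $g$ and $g+d$ lie in $G_D$, and their supports partition $D$. Let $g'$ be one of these two vectors with $|g'|\le k/2$. In either case $g'\preceq g+d$. Therefore
$$w:=\sum_{g\in F}\mu_gg'\ \preceq\ (y-d)+md\ \preceq\ y+\varepsilon d\ \preceq\ (1+\varepsilon)y .$$

Apply Step 1 with $\rho=L=2$. It gives $2^{30}\le20j^{5/4}$, so $j\ge2^{20}$. Since $20j^{5/4}\le j^4$, this $j$ is rich.

**Step 3: if $r\ge2^{20}$ is rich, then some $j\ge r^2$ is rich.** Let $g_1,\dots,g_r$ witness that $r$ is rich. Choose $y_0\succeq\sum_l g_l$ with $\|y_0\|_1\le r^4\varepsilon$.

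Apply Lemma 7 on the coordinate set $D$. It gives $z=\sum_l x_lg_l$, supported in $D$, with some $z_i=1$ and
$$\|x\|_\infty\le\xi:=\tfrac14r^{3/4},\qquad 1\le\|z\|_1\le s:=\tfrac14kr^{-1/4}.$$
Put $y=\xi y_0$. Both $y+z$ and $y-z$ lie in $T$, because
$$y\pm z=\xi\Bigl(y_0-\sum_l g_l\Bigr)+\sum_l(\xi\pm x_l)g_l .$$
Moreover, since $r\le k$,
$$\|y\|_1\le\tfrac14r^{19/4}\varepsilon\le k^{-25}\le\tfrac15 .$$

Decompose $y+z$ conformally. By (1):

- The pieces in $G_D$ have total weight at least $|y_i+1|-\sum_{l\notin D}|y_l|\ge4/5$.
- We have $\sum_g\mu_g|g|\le s+1/5\le6s/5$. So the pieces with $|g|>4s$ have total weight at most $3/10$.

Hence the pieces in $G_D$ with $|g|\le4s=k/r^{1/4}$ have total weight at least $1/2$. Their weighted sum $w$ satisfies $w\preceq y+z\preceq2y$.

Apply Step 1 with $\rho=r^{1/4}$ and $L=\tfrac12r^{19/4}$, noting that $10L\le r^5$. We obtain linearly independent $g'_1,\dots,g'_j\in G_D$ with
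$$r^{15/2}\varepsilon\le\nu(g'_1+\dots+g'_j)\le r^5j^{5/4}\varepsilon .$$
It follows that $j\ge r^2$. Consequently $r^5j^{5/4}\le j^{15/4}\le j^4$, so $j$ is rich.

Steps 2 and 3 contradict the fact that rich numbers are at most $k$. ∎

**Proof of Theorem 5.** We may assume $G\ne\emptyset$. Let $w\in\operatorname{conv}G$. By Lemma 6, $w$ is a nonnegative combination of at most $n$ members of $G$ with total weight at least $1$. So $g/n\preceq w$ for some $g\in G$, and Proposition 8 gives
$$\|w\|_1\ge\nu(w)\ge\nu(g)/n\ge n^{-31}.$$
Separate $\operatorname{conv}G$ from the open $\ell_1$-ball of radius $n^{-31}$ about the origin. This gives $p$ with $\|p\|_\infty=1$ and $p\cdot g\ge n^{-31}$ for all $g\in G$. Take $q=-n^{31}p$. ∎

## 4. From deep normal vectors to short paths

Let $P\subseteq\mathbb R^n$ be any polyhedron with a vertex. For each parallel class of edges, bounded or not, choose a nonzero vector $d$ parallel to them. Let $E$ be the set of all these vectors $\pm d$. For a vertex $u$, let $E_u\subseteq E$ consist of those that point along an edge leaving $u$.

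For an objective $c$, let $\sigma(c)$ be the number of integers $j$ such that $2^{j-1}<c\cdot d\le2^j$ for some $d\in E$.

**Proposition 9.** Let $W\ge1$. Suppose that every vertex $u$ has a vector $q_u$ with
$$q_u\cdot d\le-1\quad(d\in E_u),\qquad |q_u\cdot d|\le W\quad(d\in E). \tag{4}$$
Then:

**(a)** $\operatorname{diam}P\le2nW(1+\ln W)$.

**(b)** If $c$ is bounded above on $P$, every vertex is joined to a maximizer of $c$ by a strictly $c$-increasing path of length at most $4nW^2\sigma(c)$.

The proof follows the dual analysis of the shadow vertex method by Dadush and Hähnle [DH]. In particular, the device of shifting each normal cone into itself is theirs. There are two changes. The random perturbation comes from a convex body fitted to the edge directions, where [DH] uses a Euclidean distribution. Part (b) also keeps $c$ unperturbed and counts pivots scale by scale.

*Proof.* Translate $P$ and project all objectives orthogonally onto its direction space. We may then assume that $P$ is full-dimensional and not a point.

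The normal cones $N_u=\{p:p\cdot d\le0\text{ for all }d\in E_u\}$ have disjoint nonempty interiors. Their union $\Sigma$ is the convex cone of objectives bounded above on $P$. Define
$$K=\{p\in\Sigma:|p\cdot d|\le W\text{ for all }d\in E\}.$$
Since $E$ spans $\mathbb R^n$, this is a compact convex set with nonempty interior. By (4) it contains every $q_u$. Let $X$ be uniformly distributed on $K$.

For $p\in\operatorname{int}N_u$, put $\operatorname{gap}(p)=\min_{d\in E_u}(-p\cdot d)$. For all other $p\in\Sigma$, put $\operatorname{gap}(p)=0$.

**Small gaps are unlikely.** For $p_0\in\Sigma$ and $0<\delta<1$, we claim that
$$\Pr[\operatorname{gap}(p_0+X)\le\delta]\le n\delta. \tag{5}$$

The sets $S_u=(p_0+(1-\delta)K)\cap\operatorname{int}N_u$ partition $p_0+(1-\delta)K$ up to a null set. By convexity of $K$ and (4), the translate $S_u+\delta q_u$ lies in $(p_0+K)\cap\operatorname{int}N_u$, and all its points have gap greater than $\delta$. These translates are pairwise disjoint. So the gap exceeds $\delta$ with probability at least $(1-\delta)^n\ge1-n\delta$.

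**Shadow paths.** Fix $p_0,c\in\Sigma$ and put $p(t)=p_0+X+tc$ for $t\ge0$. Almost surely, all of the following hold:

- $p(t)\in\operatorname{int}\Sigma$ for all $t\ge0$;
- $p(0)\cdot d\ne0$ for all $d\in E$;
- no $p(t)$ is orthogonal to two nonparallel members of $E$.

The last property holds because a subspace of codimension two plus the line $\mathbb Rc$ is a null set.

The face maximizing $p(t)$ is therefore bounded and of dimension at most one. It is a vertex except at finitely many positive times, which we call *breakpoints*. At a breakpoint $t$, the maximizer moves along an edge in a direction $d\in E$ with
$$p(t)\cdot d=0,\qquad c\cdot d>0 .$$
The successive maximizers form a strictly $c$-increasing path, the *shadow path*. It runs from the maximizer of $p(0)$ to a maximizer of $c$.

**Counting breakpoints.** For a bounded interval $I=(t_0,t_1]$ with $t_0\ge0$, and for $\gamma>0$, we claim that
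$$\mathbb E\,\#\{\text{breakpoints in }I\text{ with }c\cdot d\le\gamma\}\le n\gamma|I|. \tag{6}$$

Cut $I$ into $J$ intervals $(s,s+h]$, where $h=|I|/J$. For fixed $X$ and large $J$, distinct breakpoints are more than $h$ apart. Suppose a counted breakpoint $t\in(s,s+h]$ leaves the vertex $u$ in direction $d$. Then $p(s)\in\operatorname{int}N_u$, and
$$\operatorname{gap}(p(s))\le-p(s)\cdot d=(t-s)\,c\cdot d\le\gamma h .$$
By (5), the expected number of left endpoints $s$ with gap at most $\gamma h$ is at most $Jn\gamma h=n\gamma|I|$. Fatou's lemma, as $J\to\infty$, proves (6).

**Proof of (a).** For a vertex $v$, take $p_0=0$ and $c=q_v$. For $t>W$ we have $p(t)\in\operatorname{int}N_v$. So the path ends at $v$, and all breakpoints lie in $(0,W]$.

At a breakpoint $t$ we have both $q_v\cdot d\le W$ and $q_v\cdot d=-(X\cdot d)/t\le W/t$. Apply (6) on finer and finer partitions of $(0,W]$. The expected length of the path is at most
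$$n\int_0^W\min(W,W/t)\,dt=nW(1+\ln W).$$
The starting vertex depends on $X$ but not on $v$. For any two vertices, join their two paths and use linearity of expectation.

**Proof of (b).** For a starting vertex $v$, take $p_0=Wq_v$. Then $p(0)\in N_v$ by (4), so almost surely the path starts at $v$. At each breakpoint,
$$t\,(c\cdot d)=-p(0)\cdot d\le W^2+W\le2W^2 .$$
Thus the breakpoints with $\gamma/2<c\cdot d\le\gamma$ lie in $(0,4W^2/\gamma]$. By (6), their expected number is at most $4nW^2$. Sum over the $\sigma(c)$ relevant values $\gamma=2^j$. ∎

The number of scales is bounded by a subset-sum argument due to Goemans (see [R]).

**Lemma 10.** Suppose $E\subseteq\mathbb Z^n$. Let $B$ be a nonsingular integer matrix and $\Delta\ge1$ an integer with $\|Bd\|_\infty\le\Delta$ for all $d\in E$. Then $\sigma(c)\le4n\log_2(2n\Delta)$ for every $c\in\mathbb R^n$.

*Proof.* Taking every second occupied scale gives $s\ge\sigma(c)/2$ vectors $d_i\in E$ with $c\cdot d_{i+1}>2\,c\cdot d_i>0$. Their $2^s$ subset sums are distinct. After multiplication by $B$, each coordinate of these sums takes at most $s\Delta+1$ values. Hence $2^s\le(s\Delta+1)^n$.

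The convex function $s\mapsto2^{s/n}-s\Delta-1$ vanishes at $0$. It is positive at $s_0=2n\log_2(2n\Delta)$, because $2^{s_0/n}=4n^2\Delta^2$ and $s_0\Delta\le2n^2\Delta^2$. It is therefore positive for all $s\ge s_0$, and so $s<s_0$. ∎

Under the hypotheses of both Proposition 9 and Lemma 10, we have
$$\operatorname{diam}P\le2nW(1+\ln W),\qquad \operatorname{mdiam}P\le16n^2W^2\log_2(2n\Delta). \tag{7}$$

## 5. Proofs of Theorems 1–3

**Proof of Theorem 1.** By Lemma 4, we may choose $E\subseteq\{0,\pm1\}^n$, and every tangent cone $T_u$ is conformal. Theorem 5 gives $q_u$ with $q_u\cdot d\le-1$ on $E_u$ and $\|q_u\|_\infty\le n^{31}$. Thus (4) holds with $W=n^{32}$. Apply (7) with $B=I$ and $\Delta=1$.

For the last assertion, project onto $\dim P$ coordinates chosen so that the projection is injective on the affine hull of $P$. The image is affinely isomorphic to $P$, and it is again box-integer. Indeed, each $x\in P$ is a convex combination of integer points of $P$ in the box $[\lfloor x\rfloor,\lceil x\rceil]$. The images of these points lie in every integer box that contains the image of $x$. ∎

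**Proof of Theorem 2.** We use the following theorem of Chervet, Grappe and Robert [CGR]: for every nonempty face $F$ of a box-TDI polyhedron, the direction space $\operatorname{lin}F$ has a basis forming the columns of a TU matrix.

Applied to edges, it allows us to choose $E\subseteq\{0,\pm1\}^n$.

For a facet $F$, the space $(\operatorname{lin}F)^\perp$ is the kernel of a TU matrix, so it is spanned by $\{0,\pm1\}$ vectors. One of them is not orthogonal to $\operatorname{lin}P$. With the appropriate sign, it is an outer normal $a_F$ of $F$.

At a vertex $u$, choose $\dim P$ facets through $u$ whose normals are linearly independent as functionals on $\operatorname{lin}P$. Let $q_u$ be the sum of these normals. For $d\in E_u$, the numbers $a_F\cdot d$ are nonpositive integers and are not all zero, so $q_u\cdot d\le-1$. Also $\|q_u\|_\infty\le n$. Apply (7) with $W=n^2$, $B=I$ and $\Delta=1$. ∎

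With these vectors $q_u$, the order $n^3\log n$ of the first bound in Theorem 2 also follows from the theorem of [DH] on wide normal cones.

**Proof of Theorem 3.** In each parallel class, choose an edge and $n-1$ linearly independent rows $a_1,\dots,a_{n-1}$ of $A$ that are tight on it. Define $d$ by
$$x\cdot d=\det(x,a_1,\dots,a_{n-1})\qquad\text{for all }x.$$
Then $d$ is a nonzero integer vector parallel to the edge, and $|a\cdot d|\le\Delta$ for every row $a$ of $A$.

Let $q_u$ be the sum of $n$ linearly independent rows tight at $u$. For $d\in E_u$, their products with $d$ are nonpositive integers and are not all zero. Thus (4) holds with $W=n\Delta$. Apply (7), taking for $B$ any $n$ linearly independent rows of $A$. ∎

## 6. Limits of the results

A bound polynomial in the dimension does not follow from $\{0,\pm1\}$ edge directions alone. The zonotope generated by all nonzero 0/1 vectors has such edges and has diameter $2^n-1$. The sign-preserving decomposition is what rules this out for box-integer polyhedra.

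The theorems bound the number of edges on a path. They make no claim about the cost of finding the next edge. The true exponent in Theorem 1 remains open, as does the need for the logarithm in Theorem 3.

## References

- [Ba] M. L. Balinski, The Hirsch conjecture for dual transportation polyhedra, *Math. Oper. Res.* 9 (1984).
- [B1] A. E. Black, Small shadows of lattice polytopes, arXiv:2204.09129.
- [B2] A. E. Black, Monotone diameters of lattice polytopes, arXiv:2609.08647.
- [BX] A. E. Black, L. Xue, Any proof of polynomial Hirsch must be completely incoherent, arXiv:2607.11628.
- [BDEHN] N. Bonifas, M. Di Summa, F. Eisenbrand, N. Hähnle, M. Niemeier, On sub-determinants and the diameter of polyhedra, *Discrete Comput. Geom.* 52 (2014).
- [CW] Y. Chen, A. Wiebe, Non-realizability of 4091 topological prismatoids, arXiv:2611.38348.
- [CGR] P. Chervet, R. Grappe, L.-H. Robert, Box-total dual integrality, box-integrality, and equimodular matrices, *Math. Program.* 188 (2021); arXiv:1804.08977.
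- [DH] D. Dadush, N. Hähnle, On the shadow simplex method for curved polyhedra, *Discrete Comput. Geom.* 56 (2016); arXiv:1412.6705.
- [DF] M. Dyer, A. Frieze, Random walks, totally unimodular matrices, and a randomised dual simplex algorithm, *Math. Program.* 64 (1994).
- [KK] G. Kalai, D. Kleitman, A quasi-polynomial bound for the diameter of graphs of polyhedra, *Bull. Amer. Math. Soc.* 26 (1992).
- [KO] P. Kleinschmidt, S. Onn, On the diameter of convex polytopes, *Discrete Math.* 102 (1992).
- [MT] K. Murota, A. Tamura, Discrete Fenchel duality for a pair of integrally convex and separable convex functions, arXiv preprint, August 2021; *Japan J. Indust. Appl. Math.* 39 (2022).
- [N] D. Naddef, The Hirsch conjecture is true for (0,1)-polytopes, *Math. Program.* 45 (1989).
- [NSS] H. Narayanan, R. Shah, N. Srivastava, A spectral approach to polytope diameter, *ITCS* 2022.
- [R] T. Radzik, Newton's method for fractional combinatorial optimization, *FOCS* 1992.
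- [S] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
- [TT] A. Tamura, K. Tsurumi, Directed discrete midpoint convexity, *Japan J. Indust. Appl. Math.* 38 (2021).
- [Z] G. M. Ziegler, Lectures on 0/1-polytopes, in *Polytopes: Combinatorics and Computation*, Birkhäuser, 2000.
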